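\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{subsection}

\begin{document}
\title{The cohomology of the Siegel modular group in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

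\begin{abstract}
We determine the cohomology of $\Sp_{2g}(\Z)$ in every degree, for every genus and every algebraic coefficient system, together with its decomposition according to Hecke eigenvalues. It is the cohomology of explicit finite complexes built from Grassmannians and exterior algebras. The arithmetic input is the list of level one regular algebraic cuspidal representations of general linear groups, and the knowledge of which central values of their Rankin--Selberg L-functions vanish. When the relevant central values are non-zero we obtain a closed formula.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A_g$ be the moduli stack of principally polarised complex abelian varieties of dimension $g$, and let $V_\lambda$ be an irreducible algebraic representation of $\mathbf{Sp}_{2g}$ over $\C$. We compute the groups $H^i_c(A_g,V_\lambda)$, and hence by duality the groups $H^i(\Sp_{2g}(\Z),V_\lambda)$, for all $g$, $\lambda$ and $i$.

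Taïbi \cite{Ta1} counted self-dual cuspidal representations of level one with the trace formula, and deduced the multiplicities in the discrete spectrum of $\mathbf{Sp}_{2g}$. These govern the $L^2$-cohomology. Ordinary cohomology also receives contributions from Eisenstein series attached to all the Levi subgroups. They partly cancel each other, in a way that an Euler--Poincaré characteristic cannot detect. Our main result, Theorem \ref{main}, determines all the cancellations. It is an isomorphism
$$H^i_c(A_g,V_\lambda)\simeq\bigoplus_{\varphi,\delta}H^{i-\kappa(\varphi,\delta)}\big(C(\varphi,\delta)\big).$$
Here $\varphi$ is a formal sum of twists $\pi|\cdot|^s$ of level one cuspidal representations, $\delta$ is a list of signatures, and $\kappa(\varphi,\delta)$ is an explicit integer. The complex $C(\varphi,\delta)$ has one term for each admissible way of cutting $\varphi$ into segments $\pi|\cdot|^a\boxplus\dots\boxplus\pi|\cdot|^b$. Its differential makes one more cut, and is given by integer matrices. L-functions enter the differential through a single rule:
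\begin{quote}
a segment of $\pi$ cannot be cut at a point which lies inside a smaller, nested segment of a representation $\pi'$ of opposite parity with $\LL(1/2,\pi\times\pi'^\vee)=0$.
\end{quote}
In particular neither the orders of vanishing nor the non-zero L-values affect the Betti numbers.

The proof has three steps.
\begin{enumerate}
\item At the real place, one exact functor produces all the relevant induced representations from degenerate principal series of a smaller group (section \ref{sreal}).
\item We compute the constant terms of all the relevant Eisenstein series on a lowest $K$-type. After normalisation they are monomials in linear forms (sections \ref{sint} to \ref{sct}).
\item These formulae allow us to reorder Franke's filtration by parabolic rank. Local cohomology over the centre of the enveloping algebra then replaces the dual of the space of automorphic forms by an explicit complex of induced representations (section \ref{send}).
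\end{enumerate}

Section \ref{sclosed} gives a generating function for the cohomology of $C(\varphi,\delta)$ in the absence of central zeros. For $\lambda_1+g\leq11$ the representations $\pi$ which occur are among the eleven listed in \cite[Theorem F]{CL}. In general the self-dual ones are those counted in \cite{Ta1}, and the theorem also accounts for any non-self-dual ones. We do not compute mixed Hodge structures or Galois actions. We use Arthur's classification \cite{Ar}; see the introduction of \cite{CPT} for its remaining dependence on the weighted fundamental lemma.

The study of Eisenstein cohomology, and of the role of central zeros in it, was begun by Harder (see \cite{Har}). For regular $\lambda$ there are no cancellations \cite{Fr1}, \cite{LS}. For arbitrary $\lambda$ the individual groups were known in genus one and, by Petersen \cite{Pe}, in genus two. In higher genus their alternating sum is known, as a virtual Galois representation, by \cite{Ta2}; in genus three it had been conjectured in \cite{BFG}. For constant coefficients the cohomology was computed by Hain \cite{Hai} for $g=3$ and by Ji and Payne \cite{JP} for $g=4,5$. Degrees close to the virtual cohomological dimension are studied in \cite{Van}.

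The closest earlier result is Franke's model \cite{Fr2} for the summand having the Hecke eigenvalues of the constant function. This is the case $\varphi=[2g+1]$ of our theorem, and the use of invariant forms on Levi subgroups in section \ref{scube} comes from there (see also \cite[\S3]{JP}). That central zeros obstruct the formation of residual representations of classical groups is due to Mœglin \cite{Mo}; we prove the precise form of this that we need. Our treatment of zeros and poles as products of linear forms was suggested by the point of view of Kazhdan and Okounkov \cite{KO}.

\section{Notations and definitions}\label{snot}

Let $\mathbf G=\mathbf{Sp}_{2g}$, let $\fg$ be its complex Lie algebra and let $K=\U(g)$. Fix $\lambda=(\lambda_1\geq\dots\geq\lambda_g\geq0)$, write $V=V_\lambda$ and put
$$\Lambda=\{0\}\cup\{\pm(\lambda_i+g+1-i)\ |\ 1\leq i\leq g\}.$$
``Level one'' means unramified at all primes. Parabolic induction is normalised unless we say otherwise. The contragredient $Z^\vee$ of a $(\fg,K)$-module is the $K$-finite part of its algebraic dual.

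Let $\Pi$ be the set of level one cuspidal representations $\pi$ of $\mathbf{PGL}_n/\Q$, for $n=n(\pi)\geq1$, whose infinitesimal character has $n$ distinct eigenvalues, all in $\Z$ or all in $\frac12+\Z$. This alternative is the \emph{parity} of $\pi$. Denote by $W(\pi)$ the set of eigenvalues, and put $m=m(\pi)=\lfloor n/2\rfloor$. By \cite[Lemme 4.9]{Cl}, $\pi_\infty$ is induced from discrete series $D_{w_1},\dots,D_{w_m}$ of $\GL_2(\R)$ with eigenvalues $\pm w_j$, where $w_1>\dots>w_m>0$, and from the character $\mathrm{sgn}^m$ if $n$ is odd. We call these the \emph{constituents} of $\pi_\infty$, of weights $w_j$ and $0$. If $n$ is even and the $w_j$ are integers then $m$ is even, because the central character is trivial.

We use the following facts \cite{JS}, \cite{Sh}, \cite{MW1}, \cite[Theorem 1.5.3]{Ar}. The completed function $\LL(s,\pi\times\pi'^\vee)$ is finite and non-zero at real $s\notin(0,1)$, except for simple poles at $0$ and $1$ if $\pi=\pi'$. The finite part of $\LL(s,\wedge^2\pi)$ is finite and non-zero at real $s\geq1$, except for a simple pole at $1$ if $\pi$ is self-dual with non-integral eigenvalues.

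Let $o(\pi,\pi')=o(\pi',\pi)$ be the order of $\LL(s,\pi\times\pi'^\vee)$ at $1/2$. We call $\pi$ and $\pi'$ \emph{partners} if they have opposite parities and $o(\pi,\pi')>0$.

\section{The complexes attached to a parameter}

\subsection{Parameters and segments}

A \emph{parameter} is a set $\varphi$ of pairs $u=(\pi_u,s_u)\in\Pi\times\frac12\Z$, stable under the duality $(\pi,s)\mapsto(\pi^\vee,-s)$, such that the sets $W(\pi_u)+s_u$ form a partition of $\Lambda$. There are finitely many parameters. Each defines a system of Satake parameters for $\mathbf G$, which determines it by \cite{JS}.

A \emph{letter} is an element $u\in\varphi$ with $s_u>0$. Put $u^-=(\pi_u,s_u-1)$. A \emph{link} is a letter $u$ such that $u^-\in\varphi$. Let $\Sigma$ be the set of links.

For $I\subset\Sigma$, join $u$ to $u^-$ for all $u\in I$, and join their duals. This divides $\varphi$ into segments
$$\pi[a,b]=\{(\pi,a),(\pi,a+1),\dots,(\pi,b)\}.$$
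Since $W(\pi)=W(\pi^\vee)$, a segment containing the exponent $0$, or both exponents $\pm\frac12$, is its own dual. We call it \emph{central} and denote it by $\pi[d]$, where $d=2b+1$, or by $[d]$ if $\pi$ is trivial. The other segments are \emph{positive} ($a>0$) or dual to positive ones. By the segments of $I$ we mean the positive and central ones. The segments of $\Sigma$ are called \emph{chains}.

Let $r(I)$ be the number of positive segments of $I$; it is the number of letters outside $I$. The central segments form an Arthur parameter $\psi_I$ for a group $\mathbf{Sp}_{2g_I}$. Exactly one of them has $n(\pi)$ odd, and for the others $m(\pi)d$ is even.

\subsection{Discrete data}

A \emph{type} $\delta$ assigns to each central chain $\pi[D]$ and each $1\leq j\leq m(\pi)$ an integer $\delta_{\pi,j}\equiv D \bmod 2$ with $|\delta_{\pi,j}|\leq D$. Given $I$, let $d_\pi$ be the length of the central segment of $I$ in this chain, or $0$ if there is none, and put
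$$p_{\pi,j}=(d_\pi+\delta_{\pi,j})/2,\qquad q_{\pi,j}=(d_\pi-\delta_{\pi,j})/2.$$
We say that $I$ is \emph{allowed} if all these integers are non-negative. Number the positive eigenvalues of $\psi_I$ from $1$ to $g_I$ in decreasing order, and let $e_\pi$ be the number of those which come from $\pi[d_\pi]$ and have even index. We say that $I$ is \emph{admissible} if it is allowed and, for every central segment $\pi[d_\pi]$ with $n(\pi)$ even,
\begin{equation}\label{sign}
(-1)^{e_\pi+\sum_jq_{\pi,j}}=\prod_{\pi'\neq\pi}\epsilon(1/2,\pi\times\pi')^{\min(d_\pi,d_{\pi'})}.
\end{equation}
The product is over the other central segments. In level one these root numbers depend only on the sets $W(\cdot)$.

For allowed $I$ let $L_I$ be the product over its segments of the following real groups, where the factor in brackets is present when $n(\pi)$ is odd:
$$\GL_k(\C)^m\,[\times\GL_k(\R)]\ \text{ (positive, of length $k$)},\qquad\prod_j\U(p_{\pi,j},q_{\pi,j})\,[\times\Sp_{d_\pi-1}(\R)]\ \text{ (central)}.$$
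Order the positive segments by decreasing midpoint $(a+b)/2$, breaking ties arbitrarily. Let $\mathbf P_I$ be the standard parabolic subgroup of $\mathbf G$ with Levi subgroup $\mathbf M_I=\prod\mathbf{GL}_{n(\pi)k}\times\mathbf{Sp}_{2g_I}$, the factors being in this order.

A \emph{discrete datum} is a Levi subgroup of $\mathbf G$ together with an irreducible level one representation which occurs in its discrete spectrum up to a twist and has infinitesimal character conjugate to $\lambda+\rho$.

\begin{prop}\label{data}
Conjugacy classes of discrete data correspond bijectively to triples $(\varphi,\delta,I)$ with $I$ admissible, and each occurs with multiplicity one. The corresponding representation $\tau_I$ of $\mathbf M_I$ is the product of the Speh representations attached to the positive segments and of a representation of $\mathbf{Sp}_{2g_I}$ with parameter $\psi_I$. The real component of the latter is the Adams--Johnson representation with signatures $(p_{\pi,j},q_{\pi,j})$.
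\end{prop}

This combines \cite{MW1}, \cite[Theorem 1.5.2]{Ar} and \cite{AMR}; see \cite[\S4]{Ta1} for the specialisation to level one. The right side of (\ref{sign}) is Arthur's character. The left side is the character of the Adams--Johnson representation, which is read off from any discrete series having $p_{\pi,j}$ positive and $q_{\pi,j}$ negative signs in the corresponding block, the generic one having alternating signs. Condition (\ref{sign}) is invariant under $\delta\mapsto-\delta$, which corresponds to taking contragredients.

\subsection{Definition of the complexes}

Attach to a positive chain $\pi[a,b]$ with $n(\pi)$ odd the sign
$$\eta=(-1)^{g+b+m(\pi)+N},$$
where $N$ is the number of letters $u$ with $s_u>b$ and $n(\pi_u)$ odd. For all other chains put $\eta=1$.

For a positive segment $B$ of length $k$, consider generators $y_{j,i}$ of degree $2i-1$, where $1\leq i\leq k$ and either $1\leq j\leq m$, or $j=0$ and both $i$ and $n(\pi)$ are odd. If the chain of $B$ has $\eta=1$, let $H_B$ be the exterior algebra on all these generators \emph{except} $y_{m,1}$. If $\eta=-1$, multiply this algebra by a symbol $\mathrm e_k$ of degree $k$ when $k$ is even, and put $H_B=0$ when $k$ is odd. For a central segment $B=\pi[d]$ put
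$$H_B=\bigotimes_jH^\bullet(\mathrm{Gr}(p_{\pi,j},\C^d))\ \big[\otimes H^\bullet(\mathrm{LG}(\C^{d-1}))\big],$$
where $\mathrm{LG}$ is the Lagrangian Grassmannian. Let $H_I$ be the graded tensor product of the $H_B$ over the segments of $I$.

Removing a link $\beta$ from $I$ cuts a segment $B$ into a positive upper part $B_1$ and a lower part $B_2$, which is central or empty if $B$ is central. Define $\mathrm{res}_\beta:H_I\to H_{I\smallsetminus\beta}$ by the multiplicative map $H_B\to H_{B_1}\otimes H_{B_2}$ given by
$$y_{j,i}\mapsto y_{j,i}\otimes1+1\otimes y_{j,i},\qquad\mathrm e_k\mapsto\mathrm e_{k_1}\otimes\mathrm e_{k_2},\qquad c\mapsto1\otimes c.$$
Here $c$ is any Chern class of a tautological bundle, and generators which do not exist are zero.

For $B=\pi[a,b]$ let $|B|$ be the open interval $(a-\frac12,b+\frac12)$. A link $\beta\in I$ lying in the segment $B$ is \emph{screened} in $I$ if $I$ has a segment $B'$, attached to a partner of $\pi$, such that
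$$s_\beta-\tfrac12\in|B'|\subset|B|.$$
Choose a total order on $\Sigma$ and put
$$C(\varphi,\delta)=\bigoplus_{I\text{ admissible}}H_I[-r(I)],\qquad d|_{H_I}=\sum_\beta(-1)^{\mathrm{card}\{\beta'\in\Sigma\smallsetminus I\,|\,\beta'<\beta\}}\,\mathrm{res}_\beta.$$
The sum is over the $\beta\in I$ which are not screened in $I$ and such that $I\smallsetminus\beta$ is admissible.

It remains to define the shift. Form $\nu\in\Z^g$ by listing the eigenvalues $\bigcup(W(\pi_u)+s_u)$ of each positive chain in decreasing order, the chains being ordered as in $\mathbf P_\Sigma$, followed by the positive eigenvalues of $\psi_\Sigma$ in decreasing order. Put
$$\ell=\mathrm{card}\{i<j\ |\ \nu_i<\nu_j\}+\mathrm{card}\{i\leq j\ |\ \nu_i+\nu_j<0\},\qquad\kappa(\varphi,\delta)=\ell+\frac{\mathrm{ds}(\mathbf M_\Sigma(\R))-\mathrm{ds}(L_\Sigma)}2.$$
Here $\mathrm{ds}$ is the dimension of the quotient by a maximal compact subgroup. It equals $k(k+1)/2$, $k^2$, $2pq$, $h(h+1)$ for $\GL_k(\R)$, $\GL_k(\C)$, $\U(p,q)$, $\Sp_{2h}(\R)$.

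\begin{theo}\label{main}
Each $C(\varphi,\delta)$ is a complex, and for all $g$, $\lambda$ and $i$,
$$H^i_c(A_g,V_\lambda)\simeq\bigoplus_\varphi\bigoplus_\delta H^{i-\kappa(\varphi,\delta)}\big(C(\varphi,\delta)\big).$$
The summand indexed by $\varphi$ is the generalised Hecke eigenspace for the Satake parameters of $\varphi$.
\end{theo}

\section{Computations at the real place}\label{sreal}

Fix $\varphi$ and $\delta$. Introduce a variable $t_u$ for each letter. Put $x_u=t_u-t_{u^-}$ if $u^-$ is a letter, and $x_u=t_u$ otherwise. Let $\fa_I^*$ be the space defined by $x_u=0$ for $u\in I$. Its elements are constant on the positive segments of $I$ and zero on the central ones, so that they define twists of $\mathbf M_I$ by powers of $|\det|$. For allowed $I$ the representation $\tau_{I,\infty}$ makes sense, and we denote by $Z_I(t)$ the module induced from its twist by $t\in\fa_I^*$ along $\mathbf P_I(\R)$. Put
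$$O_I=\C[[x_u\ |\ u\notin I]],\qquad S_I=\C[\xi_u\ |\ u\notin I],$$
where $u$ runs over letters, and let $x_u$ act on $S_I$ by $\partial/\partial\xi_u$.

\subsection{Overlapping chains}

Two chains $\pi[a,b]$ and $\pi'[a',b']$ \emph{overlap} if the real intervals $[a,b]$ and $[a',b']$ meet. Recall that a standard intertwining operator is non-zero wherever it is holomorphic, as one sees on sections supported in the open cell.

\begin{lemm}\label{overlap}
Let $u,v\in\varphi$ be equal or lie in distinct overlapping chains. Let $\varrho,\varrho'$ be constituents of $\pi_{u,\infty},\pi_{v,\infty}$, distinct if $u=v$. Then $\LL(z,\varrho\times\varrho')$ is finite for $z\geq-|s_u-s_v|$. The two standard intertwining operators between $\varrho|\cdot|^s\times\varrho'|\cdot|^{s'}$ and $\varrho'|\cdot|^{s'}\times\varrho|\cdot|^s$ are holomorphic isomorphisms near $(s,s')=(s_u,s_v)$.
\end{lemm}
\begin{proof}
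Let $w\geq w'$ be the weights. We claim that $|s_u-s_v|<w-w'$. This is clear if $u=v$. Otherwise the intervals $w+[a,b]$ and $w'+[a',b']$ have integer endpoints and are disjoint, by definition of a parameter. Since $[a,b]$ meets $[a',b']$, the first lies above the second. Likewise $-w+[a,b]$ lies below $-w'+[a',b']$. The claim follows.

The L-factor is a product of functions $\Gamma_\C(z+w'')$ with $w''\geq w-w'$, whence the first assertion. By the claim and \cite[Theorem 6.19]{SV} the induced representations are irreducible. The operator whose source has the larger exponent first is holomorphic: it converges if $s_u\neq s_v$, and otherwise it is a unitary operator times a finite normalising factor. It is therefore invertible. The composite of the two operators is $\LL(z)\LL(-z)/\LL(1+z)\LL(1-z)$ up to a unit, where $z=s-s'$, and this is a unit.
\end{proof}

\subsection{Reduction to degenerate principal series}

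Write $M=\mathbf M_\Sigma(\R)$ and $L=L_\Sigma$. Let $V'$ be the representation of $M$ with highest weight $\nu-\rho$. By Kostant's theorem it occurs in degree $\ell$ in the cohomology of the nilradical of $\mathbf P_\Sigma$ with coefficients in $V$. In each chain the eigenvalues fall into blocks $w+[a,b]$ of consecutive integers, $w\in W(\pi)$. These blocks and the type $\delta$ define a $\theta$-stable parabolic subalgebra $\mathfrak q=\mathfrak l\oplus\fu$ of the Lie algebra of $M$, with Levi subgroup $L$, such that $\chi=(V'^*)^{\fu}$ is a character of $L$.

Let $\mathcal R$ be cohomological induction from $\mathfrak q$ in degree $\dim(\fu\cap\mathfrak k)$. We fix the sign convention for $\delta$ so that the symplectic factor of $\mathcal R(\chi)^\vee$ is that of $\tau_{\Sigma,\infty}$. In the good range the other derived functors vanish, and $\mathcal R$ is exact and preserves irreducibility \cite[Theorem 0.50]{KV}. Call the contragredient of a standard module \emph{costandard}. Then $\mathcal R$ sends the costandard module of $L$ attached to a character of a Cartan subgroup $TA$ to the costandard module of $M$ attached to the same character, multiplied on $T$ by $\wedge^{\mathrm{top}}(\fu\cap\mathfrak p)$ (\cite[\S8.1 and Theorem 8.2.4]{Vo}; see also \cite[\S10.2]{MR}).

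Let $\Phi(Y)$ be the unnormalised induction of $\mathcal R(Y\otimes\chi)$ from $\mathbf P_\Sigma(\R)$ to $\mathbf G(\R)$. For a bounded complex $Y$ of $(\mathfrak l,L\cap K)$-modules having the generalised infinitesimal character of the trivial module, we have in hypercohomology
\begin{equation}\label{shapiro}
H^i(\fg,K;\Phi(Y)\otimes V)\simeq H^{i-\kappa(\varphi,\delta)}(\mathfrak l,L\cap K;Y).
\end{equation}
Indeed, apply Shapiro's lemma for the two inductions (\cite[III.3.3]{BW}, \cite[Theorem 6.3.4]{Vo}). Both are derived adjunctions, so they apply to complexes. Each time only one Kostant constituent has the right infinitesimal character, and the shifts are $\ell$ and $\dim(\fu\cap\mathfrak p)=\kappa-\ell$.

View $\eta$ as the character of $L$ equal to $\mathrm{sgn}\circ\det$ on the factors $\GL_k(\R)$ of the chains with sign $-1$, and trivial on the other factors. For allowed $I$, the group $L_I$ is the Levi subgroup of a standard parabolic subgroup of $L$, the upper segments of each chain coming first. Let $Y_I(t)$ be the unnormalised induction of $\eta\prod_B|\det|^{-t_B}$ from this parabolic subgroup, where $\det$ is the determinant on the factor of $\mathbf M_I$ attached to $B$. For $J\subset I$ and $t\in\fa_I^*$ there is an inclusion of spaces of functions $Y_I(t)\subset Y_J(t)$.

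\begin{prop}\label{family}
There is a $K$-type $\mu$ with the following properties for all allowed $I$.
\begin{enumerate}
\item The module $Z_I(0)$ has a unique irreducible quotient, independent of $I$. The type $\mu$ occurs once in $Z_I(0)$ and generates it.
\item The germs at $t=0$ of the holomorphic families $Z_I(t)^\vee$ and $\Phi(Y_I(t))$ are isomorphic.
\end{enumerate}
\end{prop}
\begin{proof}
Let $t\in\fa_I^*$ be small. The module $Y_I(t)$ lies in a principal series $Y_{\min}(t)$ of $L$, which is costandard. By the result just recalled, $\Phi(Y_{\min}(t))^\vee$ is induced from the following data:
\begin{itemize}
\item $\varrho|\cdot|^{s_u+t_u}$ for each letter $u$ and each constituent $\varrho$ of $\pi_{u,\infty}$, except when $u$ is in a central chain, $\varrho=D_{w_j}$ and $2s_u<|\delta_{\pi_u,j}|$;
\item the discrete series of a symplectic group with the remaining eigenvalues, in the chamber given by the signs of the $\delta_{\pi,j}$.
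\end{itemize}
Only the sign characters need checking. The element $-1$ of a factor $\R^\times$ acts by the product of its eigenvalues on $\eta$, $\chi$ and $\wedge^{\mathrm{top}}(\fu\cap\mathfrak p)$. For a positive chain of length $k$ these are $\eta$, $(-1)^{g+b+N+mk}$ and $(-1)^{mk}$. For the central chain of odd dimension they are $1$, $1$ and $(-1)^{\sum(p_{\pi,j}+q_{\pi,j})}$. In both cases the product is $(-1)^m$, as required.

The same result applied to $\psi_I$ gives the Langlands data of $\tau_{I,\infty}$. It shows that $Z_I(t)$ is a quotient of the module induced from the same data in another order. In both orders the exponents $s_u$ decrease along each chain, and chains which do not overlap appear in decreasing order. By Lemma \ref{overlap} both induced modules are isomorphic to the standard module $\mathrm{Std}(t)$ defined by these data. Its infinitesimal character is regular, so it has a unique irreducible quotient. A lowest $K$-type $\mu$ occurs once in $\mathrm{Std}(t)$ and survives in this quotient \cite[Chapter 6]{Vo}. This proves (1), and the same statement for $\Phi(Y_I(0))^\vee$.

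By generic irreducibility of parabolic induction \cite{SV}, for a dense set of small $t$ both $Z_I(t)$ and $\Phi(Y_I(t))^\vee$ are irreducible. They are then isomorphic, being quotients of $\mathrm{Std}(t)$. Now map the constant family $U(\fg)\otimes_{U(\mathfrak k)}\mu$ to each of the two families. Both maps are surjective on germs at $0$, by (1) and Nakayama's lemma on each $K$-type. A section in one kernel maps to zero in the other family for a dense set of $t$, hence identically. So the kernels are equal.
\end{proof}

Let $X_I$ and $Y_I$ be the formal completions at $0$ of $Z_I(t)^\vee$ and $Y_I(t)$, taken on each isotypic component. These components are free $O_I$-modules of finite rank, and
$$X_I\otimes_{O_I}S_I\simeq\Phi(Y_I\otimes_{O_I}S_I).$$

\subsection{Cohomology of a complex of degenerate principal series}\label{scube}

\begin{lemm}\label{cube}
Let $\cI$ be a set of allowed subsets. Consider a complex $\bigoplus_{I\in\cI}(Y_I\otimes_{O_I}S_I)[-r(I)]$ whose only components go from $I$ to $J=I\smallsetminus\beta$, and are the action of some $f_{I,J}\in O_I$ followed by the inclusion. Its $(\mathfrak l,L\cap K)$-hypercohomology is the cohomology of the complex $\bigoplus_{I\in\cI}H_I[-r(I)]$ with components $f_{I,J}(0)\,\mathrm{res}_\beta$.
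\end{lemm}
\begin{proof}
The module $Y_I\otimes S_I$ is induced from $\eta\otimes S_I$, where $L_I$ acts on polynomials by translations through the $r(I)$ characters $\log|\det|$. Evaluate cochains at $1\in L$ and restrict them to $\mathfrak l_I$. This gives a map
$$C^\bullet(\mathfrak l,L\cap K;Y_I\otimes S_I)\to C^\bullet(\mathfrak l_I,L_I\cap K;\eta\otimes S_I).$$
It is a quasi-isomorphism by Shapiro's lemma, since the split centre of $L_I$ has no zero weight on the higher cohomology of the nilradical. It commutes with $O_I$ and with the inclusions, so we obtain a map of double complexes.

The target is $\widetilde H_I\otimes S_I$, where $\widetilde H_I$ is the space of $\eta$-equivariant forms on the symmetric space of $L_I$. By the classical computation of the cohomology of compact symmetric spaces, $\widetilde H_I$ is $H_I$ with the omitted generators $y_{m,1}$ restored. Here $y_{j,i}$ is the form $\mathrm{Tr}((A^{-1}dA)^{2i-1})$ on positive hermitian matrices, or on positive symmetric matrices if $j=0$, and $\mathrm e_k$ is the Euler form. The trace forms are additive under direct sums and the Euler form is multiplicative. The tautological bundles are trivial on the compact duals of the linear factors, which consist of graphs of unitary matrices. Thus restriction from $L_I$ to $L_J$ sends $H_I$ to $H_J$ by $\mathrm{res}_\beta$.

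We may replace the omitted generators by the forms $d\log|\det|$. Then $\widetilde H_I\otimes S_I$ is the tensor product of $H_I$, with zero differential, and the polynomial de Rham complex in the variables $\xi_u$. So the inclusion $H_I\otimes1\subset\widetilde H_I\otimes S_I$ is a quasi-isomorphism. These subspaces form a double subcomplex, on which $f_{I,J}$ acts by $f_{I,J}(0)$.
\end{proof}

\section{Computation of the space of automorphic forms}

\subsection{Franke's filtration}

Let $\cA$ be the space of level one automorphic forms on $\mathbf G$ killed by a power of the annihilator of $V$ in the centre $Z(\fg)$ of $U(\fg)$. For a discrete datum $\tau_I$ let $E_I(f,t)$ be the Eisenstein series of $f\in Z_I(t)$. The derivatives at $t=0$ of the inducing sections form a module $Z_I\otimes S_I$ with contragredient $X_I$. We use three results.
\begin{enumerate}
\item[(F1)] We have $H^\bullet(A_g,V)=H^\bullet(\fg,K;\cA\otimes V)$ as Hecke modules \cite[Theorem 18]{Fr1}.
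\item[(F2)] The space $\cA$ is the direct sum of subspaces $\cA_{\mathfrak c}$ indexed by the classes of cuspidal data. The space $\cA_{\mathfrak c}$ is spanned by the Taylor coefficients at $0$ of $p(t)E_{\mathfrak c}(f,t)$, where $p$ is a non-zero polynomial removing the poles \cite[Theorem 1.4]{FS}.
\item[(F3)] The space $\cA_{\mathfrak c}$ has a finite increasing filtration whose $i$-th quotient is $\bigoplus_{i(I)=i}Z_I\otimes S_I$. Here $\tau_I$ runs over the discrete data with cuspidal support $\mathfrak c$, and the isomorphism is given by the main values at $0$ of the derivatives of $E_I$. The index $i(I)$ increases strictly with the dominant central exponent of $\tau_I$, for the dominance order \cite[Theorem 14]{Fr1}.
\end{enumerate}
In (F3) Franke's colimit is a direct sum, because a datum with regular infinitesimal character has no non-trivial automorphism.

Fix $\mathfrak c=(\varphi,\delta,I_0)$, and let $\sigma$ be its symplectic factor. Let $\cI$ be the set of discrete data with support $\mathfrak c$. They have parameter $\varphi$ and satisfy $I\supset I_0$, by \cite{JS}. We will see that they have type $\delta$, and we denote them simply by $I$. If $J\subsetneq I$ then $i(J)>i(I)$, because the exponent of $\tau_I$ is obtained from that of $\tau_J$ by averaging.

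Put $\cE=\cA_{\mathfrak c}^\vee$. By (F1) and Poincaré duality, $\mathfrak c$ contributes $H^\bullet(\fg,K;\cE\otimes V)$ to $H^\bullet_c(A_g,V)$.

For $I\in\cI$ choose $z\in Z(\fg)$ acting on $Z_I(t)$ by a non-zero polynomial $p$ such that $pE_I$ is holomorphic at $0$. This is possible because the polynomial ring is finite over the image of $Z(\fg)$. The derivatives of $pE_I$ define a morphism $Z_I\otimes S_I\to\cA_{\mathfrak c}$, equal to $z$ times the map in (F3). Transposing and dividing by $p$, we obtain
$$\mathbf e_I:\cE\to X_I\otimes\mathrm{Frac}(O_I).$$
By (F3), these maps are jointly injective, and
\begin{equation}\label{triang}
\mathbf e_I(y)\in X_I\quad\text{whenever $\mathbf e_{I'}(y)=0$ for all $I'$ with $i(I')<i(I)$.}
\end{equation}
By regularity the completion of $Z(\fg)$ surjects onto $O:=O_{I_0}$. By (F2) the map $\mathbf e_{I_0}$ alone is injective. Hence $\cE$ is a \emph{torsion-free $O$-module}, and the $\mathbf e_I$ are $O$-linear. Let $\fm$ be the maximal ideal of $O$.

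\subsection{Intertwining operators}\label{sint}

Call a letter \emph{free} if it is not in $I_0$. The free letters index the linear factors of $\mathbf M_{I_0}$, and $t_u=0$ on $\fa_{I_0}^*$ for the other letters. A parabolic subgroup $Q$ with Levi subgroup $\mathbf M_{I_0}$ is given by a \emph{word}: an ordering $u_1,u_2,\dots$ of the free letters with signs $\epsilon_i$. We write $\bar u$ for a letter with sign $-1$. Up to positive multiples the roots of $Q$ are $\epsilon_it_{u_i}$ and $\epsilon_it_{u_i}\pm t_{u_j}$ for $i<j$. We conjugate each $\mathbf P_I$ so that $\mathbf M_I\supset\mathbf M_{I_0}$, compatibly with the labelling by letters.

For a root $\alpha$ let $s(\alpha)$ be its value at $t_u=s_u$. If $s(\alpha)\geq0$ define $\gamma_\alpha$ as follows, with $\omega_u=(-1)^{2s_u}$.
\begin{itemize}
\item If $\alpha=t_u-t_v$ and $v=u^-$, then $\gamma_\alpha=x_u^{-1}$.
\item If $\alpha=t_u-t_v$ and $s_u-s_v=\frac12$, then $\gamma_\alpha=(\omega_u\alpha)^{o(\pi_u,\pi_v)}$.
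\item If $\alpha=t_u$, then $\gamma_\alpha$ is the product of the $(\omega_u\alpha)^{o(\pi_u,\pi')}$ over the segments $\pi'[2s_u]$ of $\psi_{I_0}$, multiplied by $x_u^{-1}$ if $u$ is a link and $u^-$ is not a free letter.
\item In all other cases $\gamma_\alpha=1$.
\end{itemize}
Put $\gamma_{-\alpha}=\gamma_\alpha^{-1}$. Let $c_Q$ be the product of the $\gamma_\alpha$ over the roots of $Q$ with $s(\alpha)>0$. Then $c_Q/c_{Q'}$ is the product of the $\gamma_\alpha$ over the roots of $Q$ which are not roots of $Q'$.

Let $Z_Q(t)$ be the level one part of the representation induced from $\tau_{I_0}$ along $Q$, and $M_{Q'|Q}(t)$ the global intertwining operator. By a $\mu$-vector we mean a highest weight vector of type $\mu$. In $Z_Q(t)$ they span a line.

\begin{lemm}\label{scalar}
There are $\mu$-vectors $v_Q(t)\in Z_Q(t)$, holomorphic and non-zero at $0$, such that $M_{Q'|Q}v_Q=(c_Q/c_{Q'})v_{Q'}$ for all $Q,Q'$.
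\end{lemm}
\begin{proof}
Let $Q^+=\mathbf P_{I_0}$, all of whose roots have $s(\alpha)\geq0$. Choose $v_{Q^+}$ and put $v_Q=(c_Q/c_{Q^+})M_{Q|Q^+}v_{Q^+}$. The formula follows from the functional equations, and we must show that $v_Q$ is holomorphic and non-zero at $0$.

Embed $\sigma_\infty$ in its costandard module and factor the archimedean operator into operators of rank one. Each factor either converges, or exchanges constituents belonging to two distinct overlapping chains and is holomorphic by Lemma \ref{overlap}. So the archimedean operator is holomorphic and non-zero at $0$. It does not kill $\mu$, which generates $Z_{Q^+}(0)$.

By the Gindikin--Karpelevich formula the finite places contribute a ratio of finite L-functions for each root separating $Q^+$ from $Q$. With $z=s(\alpha)+\alpha$, this is $\LL(z)/\LL(z+1)$ for $\pi_u\times\pi_v^\vee$ or $\pi_u\times\pi_v$ if $\alpha=t_u\mp t_v$. If $\alpha=t_u$ it is
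$$\frac{\LL(2z,\wedge^2\pi_u)}{\LL(2z+1,\wedge^2\pi_u)}\prod_{\pi'[d']\subset\psi_{I_0}}\frac{\LL(z-\frac{d'-1}2,\pi_u\times\pi')}{\LL(z+\frac{d'+1}2,\pi_u\times\pi')}.$$
An argument can be $\leq0$ at $t=0$ only for two distinct overlapping chains. The two representations are then distinct and the archimedean factor is finite, so the finite L-function is a unit. The roots $t_u+t_v$ give no pole, since $(\pi,\frac12)$ and $(\pi^\vee,\frac12)$ cannot be distinct letters. The facts recalled in section \ref{snot} now show that each ratio is $\gamma_\alpha$ times a unit.
\end{proof}

\subsection{Peelings}

Let $I\supset I_0$. A \emph{peeling} of $\psi_I$ is an ordering of its free letters in which $u$ precedes $u^-$ whenever both occur. Removing the letters and their duals in this order transforms $\psi_I$ into $\psi_{I_0}$, and each step lowers one length $d_\pi$ by $2$. The peeling is \emph{good} if, for all partners $\pi,\pi'$, the sign of $d_\pi-d_{\pi'}$ is constant during this process.

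Let $\Omega(I)$ be the set of parabolic subgroups of $\mathbf M_I$ obtained by writing each positive segment in increasing order, and taking on the symplectic factor a good peeling with all letters barred. For these subgroups $-x_\beta$ is a root for every $\beta\in I\smallsetminus I_0$.

Put $N_{Q|Q'}=(c_Q/c_{Q'})M_{Q|Q'}$. Any two central chains overlap. So Lemma \ref{overlap} and the computation of L-factors above show that $N_{Q|Q'}$ is a holomorphic isomorphism for $Q,Q'\in\Omega(I)$.

Let $\beta\in I\smallsetminus I_0$ and $J=I\smallsetminus\beta$. We call $\beta$ \emph{blocked} if it is screened by a central segment. This means that $\beta$ lies in a central segment $\pi[d]$ and that some partner satisfies $d_*<d_{\pi'}<d$, where $d_*=2s_\beta-1$ is the length left after the cut.

\begin{lemm}\label{peel}
Suppose that $\beta$ lies in a central segment. If it is blocked, $\psi_I$ and $\psi_J$ do not both have good peelings. If it is not blocked, deleting the letters of the upper part $B_1$ from a good peeling of $\psi_I$ gives a good peeling of $\psi_J$, and putting them in front of a good peeling of $\psi_J$ gives a good peeling of $\psi_I$.
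\end{lemm}
\begin{proof}
In the blocked case the two processes start with opposite signs for some partner, and they have the same end. Otherwise each partner starts with $d_{\pi'}>d$ or $d_{\pi'}<d_*$. Deleting the letters replaces $d_\pi$ by $\min(d_\pi,d_*)$ at each stage, which preserves the sign in both cases. The last assertion is clear.
\end{proof}

Let $\mathbf P'\subset\mathbf P_I$ be the parabolic subgroup with Levi subgroup $\mathbf M_J$ in which $B_1$ immediately precedes $B_2$.

\begin{lemm}\label{rankone}
Let $Q\subset\mathbf P_I$ and $Q'\subset\mathbf P'$ satisfy $Q\cap\mathbf M_J=Q'\cap\mathbf M_J\in\Omega(J)$. The restriction of $c_{Q'}/c_Q$ to $\fa_J^*$ equals $x_\beta^{-1}$ if $Q\cap\mathbf M_I\in\Omega(I)$, and is a polynomial otherwise.
\end{lemm}
\begin{proof}
If $B$ is positive, $Q$ shuffles $B_1$ and $B_2$. The only possible factor is $x_\beta^{-1}$. It occurs when $\beta^-$ precedes $\beta$, that is when $B$ is in increasing order.

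Let $B$ be central, let $u$ run over $B_1$ and $v$ over the free letters of $\psi_J$. The roots of $Q'$ which are not roots of $Q$ and can have $\gamma_\alpha\neq1$ are the $t_u$ with $u$ barred in $Q$, and the $t_u-t_v$ with $\bar u$ preceding $\bar v$. They all restrict to $x_\beta$. The factor $x_\beta^{-1}$ occurs exactly when $\beta$ is barred and precedes $\beta^-$, if the latter is free. Equivalently, the symplectic part of $Q$ is a peeling of $\psi_I$.

Fix a barred $u$ and a partner $\pi'$ occurring in $\psi_J$. Put $v_\pm=(\pi',s_u\pm\frac12)$ and $z=(\omega_ux_\beta)^{o(\pi,\pi')}$. We get a factor $z$ if $v_-$ is a free letter following $\bar u$, or is the top of a segment of $\psi_{I_0}$. We get a factor $z^{-1}$ if $v_+$ is a free letter following $\bar u$, and then the factor $z$ is also present. The product is thus $z$ if $d_{\pi'}=2s_u$ at the moment when $\bar u$ is read, and $1$ otherwise.

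It follows that the ratio is a polynomial, unless $Q$ gives a peeling in which no letter of $B_1$ changes a sign from $+$ to $-$. In that case it equals $x_\beta^{-1}$. Good peelings have this property. Conversely assume it and fix a partner $\pi'$. Once $\beta$ is removed, the process agrees with the given good peeling of $\psi_J$, so the sign is constant from then on. If this sign is $+$, then $d_{\pi'}<d_*$ from the start. If it is $-$, it was $-$ throughout, as only letters of $B_1$ could have changed it from $+$. Pairs of partners not involving $\pi$ are unaffected, so the peeling is good.
\end{proof}

\subsection{Constant terms and the filtration by rank}\label{sct}

Let $\CT_Q$ be the component of the constant term along $Q$ which belongs to $\tau_{I_0}$ and its small twists. Forms with support $\mathfrak c$ are determined by these components, and a meromorphic family of such forms has the same poles as its components \cite[I.3.4, I.4.10]{MW2}.

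\begin{prop}\label{ct}
\begin{enumerate}
\item Every $I\in\cI$ has type $\delta$. For a parabolic subgroup $Q$ of $\mathbf M_I$, the map $\CT_Q$ is non-zero on $\tau_I$ if and only if $Q\in\Omega(I)$. For $Q,Q'\in\Omega(I)$ we have $\CT_Q=N_{Q|Q'}(0)\CT_{Q'}$ on $\tau_I$.
\item If $r(\Sigma)=0$, $\Sigma\smallsetminus\beta\in\cI$ and $\beta$ is not blocked, then $\Sigma\in\cI$.
\item Let $F^r\subset\cE$ be the intersection of the kernels of the $\mathbf e_I$ with $r(I)<r$. The maps $\mathbf e_I$ induce an isomorphism $F^r/F^{r+1}\simeq\bigoplus_{r(I)=r}X_I$.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $g$, and may assume that $\mathbf M_{I_0}\neq\mathbf G$. A Speh representation has its only cuspidal constant term in the increasing order \cite{MW1}. So (1) holds for all $J\in\cI$ with $r(J)>0$.

For such $J$ and any word $Q$, let $Q_*\subset\mathbf P_J$ be defined by $Q_*\cap\mathbf M_J=Q\cap\mathbf M_J$. The formula for constant terms of Eisenstein series (\cite[II.1.7]{MW2}, \cite{BL}) gives $\CT_QE_J(f,t)=M_{Q|Q_*}(t)\CT_{Q_*}f$. This vanishes unless $Q\cap\mathbf M_J\in\Omega(J)$. By (1) there is a $\mu$-vector $v_J(t)\in Z_J(t)$, holomorphic and non-zero at $0$, with $\CT_{Q_*}v_J=v_{Q_*}$ for all such $Q$. Hence
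\begin{equation}\label{ctE}
\CT_QE_J(v_J(t),t)=(c_{Q_*}/c_Q)|_{\fa_J^*}\,v_Q(t)\qquad\text{if }Q\cap\mathbf M_J\in\Omega(J).
\end{equation}

\emph{Proof of (3).} The case $r=0$ is clear. For $I\in\cI$ with $r(I)>0$ choose $Q\subset\mathbf P_I$ with $Q\cap\mathbf M_I\in\Omega(I)$. Let $\cE_I\subset\cE$ be the image of the transpose of $\CT_Q:\cA_{\mathfrak c}\to Z_Q\otimes S_{I_0}$. Composing this transpose with $\mathbf e_J$ gives the transpose of $\CT_QE_J$. We claim that
\begin{equation}\label{EI}
\mathbf e_I(\cE_I)=X_I,\qquad\mathbf e_J(\cE_I)=0\ \text{ unless }J\subset I.
\end{equation}
The first equality holds because $\CT_Q$ is injective on $Z_I(0)$. If $r(J)>0$ and $\beta\in J\smallsetminus I$, then $x_\beta$ is a root of $Q$, so that $Q\cap\mathbf M_J\notin\Omega(J)$. If $r(J)=0$, then $\CT_Q$ kills $\tau_J$ by the criterion for square-integrability \cite[I.4.11]{MW2}, since the first exponent of $Q$ is positive. This proves the claim.

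Let $0\neq y\in F^r$ with $r>0$, and take $I$ with $\mathbf e_I(y)\neq0$ and $i(I)$ minimal. Then $r(I)\geq r$. By (\ref{triang}) and (\ref{EI}) we can kill $\mathbf e_I(y)$ by subtracting an element of $\cE_I\subset F^r$. Among the other $\mathbf e_J(y)$ this changes only those with $J\subsetneq I$, which have larger index. Repeating the operation we find $F^r=\sum_{r(I)\geq r}\cE_I$, and (3) follows from (\ref{EI}).

\emph{Proof of (1) and (2).} We may assume $r(\Sigma)=0$. Let $J=\Sigma\smallsetminus\beta\in\cI$, so that $E_J$ depends on the single variable $x_\beta$. If $E_J$ has a pole, its leading Laurent coefficient is a morphism on $Z_J(0)$, and so is non-zero on $v_J$. Formula (\ref{ctE}) and Lemmas \ref{peel} and \ref{rankone} therefore show the following. If $\beta$ is blocked, $E_J$ is holomorphic. If not, it has a simple pole, and the residue on $v_J$ has constant terms $v_Q(0)$ for $Q\in\Omega(\Sigma)$ and no others.

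All exponents of this residue are negative, so it is square-integrable. It generates a semisimple quotient of $Z_J(0)$. By Proposition \ref{family} this is the irreducible representation $Z_\Sigma(0)$, of type $\delta$. This proves (2). The assertions of (1) hold for this representation, since they hold on a $\mu$-vector.

It remains to see that these residues span the square-integrable part of $\cA_{\mathfrak c}$. Otherwise there is $y\in\cE$ which kills all the residues and does not belong to $F^1$. For $r(J)=1$ the element $\mathbf e_J(y)$ then has no pole. By (3) we can modify $y$ by an element of $F^1$ so that all these $\mathbf e_J(y)$ vanish. Then $\fm y\subset F^2$. By (3) the isotypic components of $F^2$ have depth at least $2$, so $\mathrm{Ext}^1_O(O/\fm,F^2)=0$. After modifying $y$ by an element of $F^2$ we get $\fm y=0$ and $y\neq0$. This is impossible since $\cE$ is torsion-free.
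\end{proof}

We can now define $v_I$ and $\cE_I$ when $r(I)=0$ as well, and (\ref{EI}) remains true.

\subsection{Computation of the differentials}\label{send}

Let $R\Gamma_\fm\cE$ be the extended \v Cech complex of $\cE$ for the coordinates $x_u$ of $O$. By Wigner's lemma $\fm$ acts by zero on $H^\bullet(\fg,K;-\otimes V)$. So this cohomology vanishes for the terms in which some $x_u$ is inverted, and $R\Gamma_\fm\cE\to\cE$ induces an isomorphism on hypercohomology.

The local cohomology of $X_I$ is $X_I\otimes_{O_I}S_I$, placed in degree $r(I)$. By Proposition \ref{ct}(3), the $r$-th graded piece of the filtered complex $R\Gamma_\fm\cE$ has cohomology only in degree $r$. Such a complex is isomorphic in the derived category to the first page of its spectral sequence \cite[Proposition 3.1.8]{BBD}. Thus we may replace $\cE$ by a complex
\begin{equation}\label{cousin}
\bigoplus_{I\in\cI}(X_I\otimes_{O_I}S_I)[-r(I)],
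\end{equation}
whose differential consists of connecting morphisms. By (\ref{EI}) the component from $I$ to $J$ vanishes unless $J=I\smallsetminus\beta$ for some $\beta$. In that case the formula
$$\mathbf e_I(y)\mapsto x_\beta\mathbf e_J(y)\qquad(y\in\cE_I)$$
defines a morphism $\partial_{I,J}:X_I\to X_J/x_\beta X_J$. The extension of $X_I$ by $X_J$ is the pull-back along $\partial_{I,J}$ of
$$0\to X_J\xrightarrow{x_\beta}X_J\to X_J/x_\beta X_J\to0.$$
So the component is $\partial_{I,J}$ followed by the inclusion $S_I\subset S_J$, with the \v Cech sign. Ordering the links before the other letters, this is the sign in the definition of $C(\varphi,\delta)$.

Identify $X_I$ with $\Phi(Y_I)$ by Proposition \ref{family}. Scale these isomorphisms by units so that the vectors $v_I^*$ dual to the $v_I$ correspond to $v_{I_0}^*$ under the inclusions $Y_I(t)\subset Y_{I_0}(t)$.

\begin{lemm}\label{diff}
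For $I$ and $J=I\smallsetminus\beta$ in $\cI$, the map $\partial_{I,J}$ is the inclusion multiplied by an element $f_{I,J}\in O_I$. We have $f_{I,J}(0)=0$ if $\beta$ is screened in $I$, and $f_{I,J}=1$ otherwise.
\end{lemm}
\begin{proof}
Define $f_{I,J}$ by $\partial_{I,J}v_I^*=f_{I,J}v_J^*$. The difference between $\partial_{I,J}$ and $f_{I,J}$ times the inclusion kills the type $\mu^\vee$. Every non-zero submodule of $X_J/\fm X_J$ contains this type, by Proposition \ref{family}. By induction the difference vanishes modulo every power of $\fm$, so it is zero.

Let $Q$ be the word defining $\cE_I$, and take for $y$ the image of $v_Q^*$. By (\ref{ctE}),
$$f_{I,J}=(x_\beta c_{Q_*}/c_Q)|_{\fa_I^*},$$
where we restrict to $\fa_J^*$ first. Indeed $\Omega(I)$ and $\Omega(J)$ are non-empty, so by Lemma \ref{peel} $\beta$ is not blocked and $Q\cap\mathbf M_J\in\Omega(J)$. Lemma \ref{rankone} gives $f_{I,J}=(c_{Q_*}/c_{Q'})|_{\fa_I^*}$.

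This is a product over the pairs $(A,A')$ of positive segments of $J$ such that $A$ precedes $A'$ in $\mathbf P_J$ and follows it in $\mathbf P'$. They lie in different chains, so only partners contribute. For such a pair all the forms $\omega_u(t_u-t_v)=\omega_v(t_v-t_u)$, with $u\in A$ and $v\in A'$, have the same restriction $z$ to $\fa_J^*$. The contribution is $z^{on}$, where $o>0$ is the order of the central zero and
$$n=\mathrm{card}\{u\in A\ |\ s_u-\tfrac12\in|A'|\}-\mathrm{card}\{u\in A\ |\ s_u+\tfrac12\in|A'|\}.$$
Only the two endpoints of $|A|$ survive in this difference. Say that two intervals \emph{cross} if they meet and neither contains the other. The midpoint of $A$ is at least that of $A'$, so $n=1$ if $|A|$ and $|A'|$ cross, and $n=0$ otherwise. Hence $f_{I,J}=1$, unless some crossing pair of partners is ordered differently in $\mathbf P_J$ and $\mathbf P'$, in which case $f_{I,J}(0)=0$.

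Crossing segments have distinct midpoints, so such a pair consists of $B_1$ or $B_2$ and another positive segment $B'$. Suppose first that $B$ is positive. If $B'$ screens $\beta$, it crosses both $B_1$ and $B_2$ and lies between them in $\mathbf P_J$. Since $B_1$ and $B_2$ are adjacent in $\mathbf P'$, one of the two pairs is reversed. Conversely, suppose that $(B_1,B')$ is crossing and reversed. Then the midpoint of $B'$ is less than that of $B_1$ and at least that of $B$. The first fact shows that $|B'|$ contains the cut point and ends before $|B|$ does. The second then gives $|B'|\subset|B|$. The case of $B_2$ is symmetric.

If $B$ is central, $B_1$ is the last positive segment in $\mathbf P'$. A pair $(B_1,B')$ is crossing and reversed exactly when $|B'|$ contains the cut point and ends before $|B|$ does. As $B'$ is positive, this says that it screens $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
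By Lemma \ref{diff}, the complex (\ref{cousin}) is the image under $\Phi$ of a complex as in Lemma \ref{cube}. By that lemma and (\ref{shapiro}), the contribution of $\mathfrak c$ is the cohomology, shifted by $\kappa(\varphi,\delta)$, of $\bigoplus_{I\in\cI}H_I[-r(I)]$ with the maps $\pm\mathrm{res}_\beta$ for the unscreened links.

By Propositions \ref{data} and \ref{ct}(1), the sets $\cI$ attached to the cuspidal data with given $(\varphi,\delta)$ form a partition of the set of admissible subsets. It remains to check that if $I$ and $J=I\smallsetminus\beta$ are admissible and $\beta$ is not screened, they have the same cuspidal support. If $\beta$ is in a positive segment this follows from \cite{MW1}. Otherwise it follows from multiplicity one and Proposition \ref{ct}(2), applied to $\mathbf{Sp}_{2g_I}$ and the support of $\tau_J$. So $C(\varphi,\delta)$ is the direct sum of the complexes just obtained.

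Finally, $\cA_{\mathfrak c}$ lies in the generalised Hecke eigenspace of $\varphi$, and the unramified Hecke operators of $\mathbf{Sp}_{2g}$ are their own transposes.
\end{proof}

\section{Application to Betti numbers}

\subsection{A closed formula}\label{sclosed}

Poincaré polynomials are written in the variable $T$. For a chain, let $h_k$ be the Poincaré polynomial of the space $H_B$ defined by its $\pi$ and $\eta$ for a positive segment of length $k$, with $h_0=1$. Put $h=\sum_kh_k\zeta^k$. Put $\vartheta=\zeta$ if $\eta=1$ and $\vartheta=T^2\zeta^2$ if $\eta=-1$.

For a central chain let $d_0$ be the smallest allowed length, that is $\max_j|\delta_{\pi,j}|$, or $1$ if $\pi$ is trivial. Let $h'_k$ be the Poincaré polynomial of $H_{\pi[d_0+2k]}$, and put $h'=\sum_kh'_k\zeta^k$.

\begin{theo}\label{closed}
Assume that there are no $u,v\in\varphi$ such that $\pi_u,\pi_v$ are partners and $s_u-s_v=\frac12$. Then $C(\varphi,\delta)=0$ unless $\Sigma$ is admissible. In that case the Poincaré polynomial of its cohomology is the product over the chains of the following coefficients:
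$$[\zeta^k]\ \frac{1+T\vartheta}{1+T-T(1-\vartheta)h}\quad\text{for a positive chain of length $k$,}$$
$$[\zeta^{(D-d_0)/2}]\ \frac{(1-\zeta)h'}{1+T-T(1-\zeta)h}\quad\text{for a central chain $\pi[D]$.}$$
\end{theo}
\begin{proof}
No link is screened. All root numbers in (\ref{sign}) are $1$, by the functional equation for opposite parities and by \cite[Theorem 1.5.3]{Ar} for equal parities. Lowering $d_\pi$ by $2$ changes both $e_\pi$ and $\sum_jq_{\pi,j}$ by $m(\pi)$ modulo $2$, and shifts the indices of the other eigenvalues by even numbers. So the allowed sets are all admissible or all inadmissible. In the first case $C(\varphi,\delta)$ is a tensor product over the chains.

Fix a chain. The duals of the spaces $H_B$ of all lengths form an algebra $R$, with product dual to restriction. The factor attached to a positive chain is dual to the part of length $k$ of the bar complex computing $\mathrm{Tor}^R(\C,\C)$. For a central chain we get $\mathrm{Tor}^R(\C,R')$ instead, where $R'=\bigoplus_kH_{\pi[d_0+2k]}^*$.

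The generators $y_{j,i}$ are primitive. Hence $R=\bigoplus_{k\geq0}R_k\theta^k$, where $\C=R_0\subset R_1\subset\cdots$ are subalgebras of an exterior algebra. The central element $\theta$ is dual to $1$ in length $1$ if $\eta=1$, and to $\mathrm e_2$ if $\eta=-1$. For $k,l\geq1$ we have $R_kR_l\subset R_{\max(k,l)}\subset R_{k+l-1}$. So the augmentation ideal of $R/\theta R$ has square zero, and its series is $(1-\vartheta)h-1$. Let $R$ act on $\C[\theta]$ through the augmentation of the exterior algebra. Then
$$\mathrm{Tor}^R(\C,\C[\theta])=\mathrm{Tor}^{R/\theta R}(\C,\C)$$
is the tensor space on this ideal, shifted by one, and has series $1/(1+T-T(1-\vartheta)h)$.

As $\theta$ acts by zero on $\mathrm{Tor}^R(\C,-)$, the sequence $0\to\C[\theta]\to\C[\theta]\to\C\to0$ gives the first formula. The algebra $R$ acts on $R'$ through $\C[\theta]$. The element $\theta$ acts injectively, because Chern classes generate the cohomology of the Grassmannians. So $R'$ is a sum of shifted copies of $\C[\theta]$, counted by $(1-\zeta)h'$, which gives the second formula.
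\end{proof}

\subsection{Example: central zeros in genus $3$}

Let $\lambda=(a,a,0)$, let $f$ be an eigenform of weight $2a+6$ for $\mathrm{SL}_2(\Z)$, and let $\varphi$ have chains $f[2]$ and $[3]$. The links are $\alpha=(f,\frac12)$ and $\beta=(1,1)$. For $\delta=0$ we have $\kappa=4$, and the terms of the complex are as follows.
$$\begin{array}{c|cccc}
I&\{\alpha,\beta\}&\{\beta\}&\{\alpha\}\ \text{(if $\epsilon(f)=1$)}&\emptyset\\\hline
H_I[-r(I)]&(1+T^2)^2&T(1+T^2)&T(1+T^2)&T^2
\end{array}$$
The types $\delta=\pm2$ occur only if $\epsilon(f)=-1$, with $I=\{\alpha\}$ and $\kappa=5$. If $\LL(1/2,f)=0$, then $\beta$ is always screened and $\alpha$ is screened in $\{\alpha\}$, so that only the surjection from $\{\alpha,\beta\}$ to $\{\beta\}$ remains. The contribution of $\varphi$ to $H^\bullet_c(A_3,V_\lambda)$ is therefore
$$\begin{cases}
T^8&\text{if }\LL(1/2,f)\neq0,\\
T^5+2T^6+T^7+T^8&\text{if }\LL(1/2,f)=0\text{ and }\epsilon(f)=1,\\
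4T^6+T^8&\text{if }\epsilon(f)=-1.
\end{cases}$$

\section{Reliability}

The formulae involve several signs and shifts, so we compare them with known results.

\begin{enumerate}
\item Let $g=2$ and $\lambda=(a,b)\neq0$ with $a+b$ even. The table lists the contributions involving a proper Levi subgroup. In it $f$ is an eigenform of weight $k$, and a positive chain of length one is denoted by its letter. The result agrees with \cite[Theorem 2.1]{Pe}, including the dependence on central values.
$$\begin{array}{l|l|l}
\text{chains}&\text{conditions}&\text{contribution}\\\hline
(1,a+2),\ \mathrm{Sym}^2f&k=b+2&2T^2\\
(1,b+1),\ \mathrm{Sym}^2f&k=a+3&2T^3\\
(f,\frac{a+b+3}2),\ [1]&k=a-b+2&T^2\\
(f,\frac{a-b+1}2),\ [1]&k=a+b+4,\ a>b&T^3\\
f[2],\ [1]\quad(\delta=0)&k=2a+4,\ a=b\text{ odd}&T^3\\
&k=2a+4,\ a=b\text{ even},\ \LL(\frac12,f)\neq0&T^4\\
&k=2a+4,\ a=b\text{ even},\ \LL(\frac12,f)=0&T^2+T^3+T^4\\
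(1,a+2),\ (1,b+1),\ [1]&a>b>0\text{ even}&T^2\\
(1,a+2),\ [3]&b=0&T^3\\
1[a+1,a+2],\ [1]&a=b\text{ odd}&T^3
\end{array}$$

\item For $\lambda=0$ and $g\leq5$ the only parameter is $[2g+1]$. Theorem \ref{closed} gives the coefficient of $\zeta^g$ in
$$\frac{1+\sum_{k\geq1}T^{2k}\prod_{j=1}^{k-1}(1+T^{2j})\,\zeta^k}{1-T^6\zeta^3-(T^{10}+T^{15})\zeta^5-\cdots}.$$
Besides $T^{2g}\prod_{j=1}^{g-1}(1+T^{2j})$ we find $T^6$, $T^8$ and $2T^{10}+T^{12}+T^{15}$ for $g=3,4,5$. These are the results of \cite{Hai} and \cite{JP}.

\item For $\lambda=0$ and $g=6,7$ the form $\Delta$ of weight $12$ appears. In genus $6$ the parameters $[13]$ and $\Delta[2]\boxplus[9]$ have Euler characteristics $37$ and $9$. In genus $7$ the parameters with chains
$$[15];\qquad\Delta[4],\,[7];\qquad(1,7),\,\Delta[2],\,[9];\qquad1[5,6],\,(\Delta,\tfrac32),\,[7]$$
have Euler characteristics $73$, $35$, $-9$ and $5$. The totals $46$ and $104$ are the values of $e(A_6)$ and $e(A_7)$ obtained from the masses of \cite{Ta1} in the appendix to \cite{HT}.
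\end{enumerate}

\end{document}
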